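\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{notation}[dfn]{Notation}
\theoremstyle{plain}
\newtheorem{theorem}[dfn]{Theorem}
\newtheorem{lemma}[dfn]{Lemma}
\newtheorem{proposition}[dfn]{Proposition}
\newtheorem{question}[dfn]{Question}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\BL{{\mathbb L}}
\def\CO{{\mathcal O}}
\def\CD{{\mathcal D}}
\def\CB{{\mathcal B}}
\def\CN{{\mathcal N}}
\def\CT{{\mathcal T}}
\def\KO{\widetilde{KO}}
\def\si{\sigma}
\def\Si{\Sigma}
\def\la{\lambda}
\def\t{\widetilde}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Alt}{\operatorname{Alt}}

\begin{document}

\title{Euclidean orbifolds and log canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
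We show that every compact connected smooth manifold is PL homeomorphic to the dual complex of an isolated log canonical singularity. A closed $n$-manifold is also the dual complex of a log canonical singularity of dimension $n+1$.
\end{abstract}

\maketitle

\section{Introduction}

Every finite connected complex is, up to homotopy, the dual complex of a resolution of a normal singularity \cite{K2}. For log terminal singularities, in contrast, this complex is contractible \cite{dFKX}. Log canonical (lc) singularities lie between these extremes. If $(x\in X)$ is lc and is log terminal (klt) away from $x$, then the divisors of discrepancy $-1$ form a complex $\CD(X)$, which is well defined up to PL homeomorphism. Its links are dual complexes of log Calabi--Yau pairs, and are expected to be finite quotients of spheres \cite{KX}. Much less is known about its global topology. This is among the main open problems on dual complexes listed by Koll\'ar in \cite[(5.1)]{K2}, and its basic case is

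\begin{question}
Which compact manifolds are dual complexes of log canonical singularities?
\end{question}

Certain aspherical manifolds arise from the cusps of Tsuchihashi \cite{Ts}. Koll\'ar \cite{K1} realized all closed surfaces. Figueroa and Moraga \cite{FM} realized, up to homotopy, the closed $3$-manifolds which embed smoothly in $\R^4$, and proposed to study more general smooth manifolds by means of complexes of lattice polytopes. We answer the question for smooth manifolds in all dimensions:

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected smooth manifold of dimension $n\ge 1$, possibly with boundary.

1. There is an isolated log canonical singularity $(x\in X)$ such that $K_X$ is Cartier and $\CD(X)$ is PL homeomorphic to $M$.

2. If $M$ is closed, there is a log canonical singularity $(x\in X)$ of dimension $n+1$, klt away from $x$, such that $2K_X$ is Cartier and $\CD(X)$ is PL homeomorphic to $M$.
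\end{theorem}

In particular, every compact connected PL manifold of dimension $\le 7$ occurs, since it is smoothable. So does every finite connected homotopy type, since we can take for $M$ a regular neighborhood in a Euclidean space. The dimension in part 2 is the least possible. We do not know whether $X$ can be isolated and of dimension $n+1$ at the same time, and our method does not treat non-smoothable PL manifolds.

The proof goes through {\em cubical orbifolds}. These are Euclidean orbifolds, possibly incomplete, whose holonomy consists of signed permutations and integer translations; see \S\ref{sec:prelim}. Theorem \ref{thm:main} is the combination of a topological and an algebro-geometric statement.

\begin{theorem}\label{thm:top}
For every compact connected smooth manifold $M$ there are an integer $c\ge1$ and a cubical orbifold $\CO$ whose underlying space $|\CO|$ contains an open subset PL homeomorphic to $M\times \R^c$. If $M$ is closed, $\CO$ can be chosen without mirrors.
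\end{theorem}

\begin{theorem}\label{thm:alg}
Let $P$ be a compact connected polyhedron of dimension $n\ge1$. Suppose that $P\times\R^c$ is PL homeomorphic to an open subset of $|\CO|$, where $\CO$ is a cubical orbifold. Then part 1 of Theorem \ref{thm:main} holds with $P$ in place of $M$. If $\CO$ has no mirrors, then part 2 holds as well.
\end{theorem}

Orbifold points cannot be avoided in Theorem \ref{thm:top}, since flat manifolds have zero rational Pontryagin classes. We produce the characteristic classes of $M$ from symmetric powers of an elliptic curve, which are smooth manifolds underlying flat orbifolds and which contain complex projective spaces. (Symmetric powers are used in a similar way in \cite{BM}, to compute skeleta of hyperk\"ahler degenerations.) To pass from these examples to arbitrary vector bundles we use the Segal--Becker splitting of $BO$. It requires stable maps, which we convert to actual maps by performing Quillen's plus construction inside the class of cubical orbifolds.

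The proof of Theorem \ref{thm:alg} follows Koll\'ar's strategy \cite{K1} of constructing the exceptional divisor first. Varieties were glued along polyhedral complexes in \cite{KK}, and toric varieties were used for this purpose in \cite{Mumford, FM}. The device of carrying out the gluing on a finite cover of an orbifold, and then dividing by the deck group, comes from \cite{Kap}. We obtain a union $Z$ of toric varieties with trivial canonical bundle, and $X$ is a quotient of a deformation of the cone over $Z$. To make the singularity isolated we first multiply $Z$ by an abelian variety on which the deck group acts freely.

\section{Preliminaries}\label{sec:prelim}

\begin{notation}
Varieties are defined over $\C$. We set $T^N=(\R/\Z)^N$ and regard $I=(-\frac12,\frac12)$ as an open subset of $\R/\Z$. The symmetric group is $\Si_m$, and $B_N$ is the group of signed permutation matrices, acting on $T^N$. Smooth manifolds carry their Whitehead PL structures.
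\end{notation}

\medskip
{\bf Dual complexes.} Let $X$ be lc and klt away from $x$. Take a log resolution $f:X'\to X$ and write $K_{X'}+\Delta=f^*K_X$. Then $\CD(X)$ is the dual complex of the sum $\Delta^{=1}$ of the components with coefficient $1$. Up to PL homeomorphism it is independent of $f$ and agrees with the dual complex of a dlt modification; see \cite[Proposition 11]{dFKX} and its proof.

We will use inversion of adjunction \cite{Kaw}. Let $Y$ be normal, $W$ a reduced divisor and $H$ an effective $\mathbb Q$-divisor having no common component with $W$, such that $K_Y+W+H$ is $\mathbb Q$-Cartier. Then $(Y,W+H)$ is lc near $W$ if and only if the normalization of $W$, with the different as boundary, is lc.

\medskip
{\bf Cubical orbifolds.}

\begin{dfn}
A {\em cubical orbifold} $\CO=(\t A,G,\delta)$ consists of a subgroup $G<B_N$, a Hausdorff $G$-manifold $\t A$ (possibly disconnected) and an equivariant local homeomorphism $\delta:\t A\to T^N$. Its {\em underlying space} is $|\CO|=\t A/G$. A point of $\t A$ is {\em free} if its stabilizer is trivial. We say that $\CO$ has {\em no mirrors} if no reflection in $G$ fixes a point of $\t A$.
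\end{dfn}

The map $\delta$ gives $\t A$ a flat structure, so $|\CO|$ is a polyhedron. An element $g\in G$ acts near each of its fixed points by the matrix $g$; hence free points are dense. Replacing $(\t A,G)$ by $(B_N\times_G\t A,B_N)$ does not change $|\CO|$, so we can always enlarge the group to $B_N$.

\begin{dfn}
A real-analytic manifold $A$ without boundary is {\em cubical} if there are a cubical orbifold $\CO=(\t A,G,\delta)$ and a $G$-invariant real-analytic map $\pi:\t A\to A$ which induces a homeomorphism $|\CO|\to A$ and is a local diffeomorphism at every free point.
\end{dfn}

Such an orbifold has no mirrors, since a general point of a mirror would give a boundary point of $A$. Open subsets and products of cubical manifolds are cubical. The main example is the complex manifold $\Sym^n E=E^n/\Si_n$, where $E=\C/(\Z+i\Z)=T^2$.

\begin{lemma}\label{lem:PL}
If $A$ is cubical, then the polyhedron $|\CO|$ is PL homeomorphic to $A$.
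\end{lemma}
\begin{proof}
A suitable invariant linear triangulation of $\t A$ descends to a triangulation of $|\CO|$. Composed with $\pi$, it gives a triangulation of $A$ which is analytic on every closed simplex. There is also a Whitehead triangulation of $A$ with this property: embed $A$ analytically in a Euclidean space, take a secant approximation of a smooth triangulation \cite{Munkres}, and project it to $A$ by the analytic tubular retraction. The two polyhedra are therefore related by a homeomorphism with locally subanalytic graph. By the theorem of Shiota and Yokoi \cite{SY}, any two such polyhedra are PL homeomorphic.
\end{proof}

\medskip
{\bf Stable maps.} For a real vector bundle $\tau$ we let $[\tau]$ denote its reduced class in $\KO$. Set $Q=\Omega^\infty\Sigma^\infty$. If $K$ is a finite connected pointed complex, then $\{K,A\}=[K,Q(A)]$ is the abelian group of stable maps. Each $\alpha\in\{K,A\}$ induces $\alpha^*:\KO(A)\to\KO(K)$, and $\alpha^*$ is additive in $\alpha$. Let $\eta$ be the universal bundle over $BO(2)$. The following is the real analogue of a theorem of Segal \cite{S1}.

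\begin{theorem}[Becker \cite{Becker}]\label{thm:becker}
For every $\xi\in\KO(K)$ there is $\beta\in\{K,BO(2)\}$ such that $\beta^*[\eta]=\xi$.
\end{theorem}

For a connected CW complex $A$ with base point $a_0$, set $A_m=(A^m\times E\Si_m)/\Si_m$. Let $A_\infty$ be the telescope of the maps $A_m\to A_{m+1}$ which add a copy of $a_0$. A vector bundle $\tau$ on $A$ gives the bundle $\tau_m=(\tau^m\times E\Si_m)/\Si_m$ on $A_m$. We write $A_+$ for $A$ with a disjoint base point, and $Q_0(A_+)$ for the zero component of $Q(A_+)$. The fiber of $Q(A_+)\to Q(S^0)$ is $Q(A)$, which gives a map $Q(A)\to Q_0(A_+)$.

\begin{theorem}[Barratt--Priddy--Quillen, Segal]\label{thm:BPQ}
There is an acyclic map $j:A_\infty\to Q_0(A_+)$. For every vector bundle $\tau$ on $A$ there is a class $\theta_\tau\in\KO(Q_0(A_+))$ such that:

1. The restriction of $j^*\theta_\tau$ to $A_m$ is $[\tau_m]$.

2. For $\alpha\in\{K,A\}$, the pull-back of $\theta_\tau$ under $K\to Q(A)\to Q_0(A_+)$ is $\alpha^*[\tau]$.
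\end{theorem}

Here $j$ is the group completion map, and $\theta_\tau$ is the infinite loop map extending $\tau:A\to\Z\times BO$, for the infinite loop structure given by Whitney sum; see \cite{S2}. For the acyclicity of $j$ see \cite{MS, RW}.

\section{Tangent bundles of cubical manifolds}

Let $K$ be a finite connected complex. We call a class $\xi\in\KO(K)$ {\em cubical} if $\xi=f^*[TA]$ for some map $f$ from $K$ to a cubical manifold $A$. The goal of this section is

\begin{theorem}\label{thm:bundles}
Every class in $\KO(K)$ is cubical.
\end{theorem}

\medskip
{\bf Configuration spaces.} Let $A$ be a connected cubical manifold of dimension $N$, with the orbifold $(\t A,G,\delta)$. We take as its base point the image $a_0$ of a free point $\tilde a$. For $m\ge2$ and $d\ge3$ set
$$
A_{m,d}=\{(a_i,y_i)_{i=1}^m\in(A\times I^d)^m:\ y_i\ne y_j \text{ for } i\ne j\}/\Si_m .
$$
Since $\Si_m$ acts freely, this is a cubical manifold. Its cover is an open subset of $(\t A\times I^d)^m$, and its group is $G\wr\Si_m$. The configurations with all $a_i=a_0$ define a subgroup $\Si_m<\pi_1(A_{m,d})$. Moreover $\bigcup_d A_{m,d}$ is a model of $A_m$, and
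\begin{equation}\label{eq:tangent}
TA_{m,d}\cong\tau_m|_{A_{m,d}},\qquad \tau=TA\oplus\R^d .
\end{equation}

A transposition fixes a set of large codimension in $(\t A\times I^d)^m$, so allowing two points to collide would destroy the manifold structure. We get around this by writing the transposition, locally, as a product of rotations.

\begin{lemma}\label{lem:handle}
Suppose that $k=N+d$ is even. Then there are a cubical manifold $\widehat A$ and an open embedding $A_{m,d}\times(-\frac12,-\frac14)\to\widehat A$ which kills the subgroup $\Si_m<\pi_1(A_{m,d})$.
\end{lemma}
\begin{proof}
Group the flat coordinates centered at $(\tilde a,0)\in\t A\times I^d$ into complex coordinates $z_1,\dots,z_{k/2}$, so that $z_1$ is made of two coordinates of $I^d$. Let $\Delta=\prod_b\Delta_b$ be a small polydisk centered at this point. Choose distinct nonzero $y_3,\dots,y_m\in I^d$ and small balls $\Delta^{(i)}$ centered at $(\tilde a,y_i)$. We may assume that $\Delta,\Delta^{(3)},\dots,\Delta^{(m)}$ consist of free points, embed both in $T^k$ and in $A\times I^d$, and have disjoint projections to $I^d$. Set
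$$
V=\Delta\times\Delta\times\Delta^{(3)}\times\dots\times\Delta^{(m)}\subset T^{km},
$$
and write $z,z'$ for the coordinates on the first two factors. Let $s_b\in B_{km}$ exchange $z_b$ with $z_b'$. These elements generate a group $H\cong(\Z/2)^{k/2}$ preserving $V$. Their product $g$ is the transposition $(12)\in G\wr\Si_m$. The quotient
$$
A'=V/H=\prod_b\Sym^2\Delta_b\times\Delta^{(3)}\times\dots\times\Delta^{(m)}
$$
is a contractible cubical manifold.

Consider the open subset
$$
V^\circ=\Bigl\{z_1\ne z_1',\quad \operatorname{Re}\frac{z_b-z_b'}{z_1-z_1'}>0\ \text{ for } b\ge2\Bigr\}\subset V .
$$
The involution $g$ acts on it freely. An element of $H\setminus\{1,g\}$ changes the sign of one of the ratios, so it moves $V^\circ$ off itself. Since $z_1\ne z_1'$, the set $V^\circ$ also lies in the cover of $A_{m,d}$. By the choice of the neighborhoods, all elements of $G\wr\Si_m$ other than $1,g$ move it off itself. Thus $U=V^\circ/\langle g\rangle$ is an open subset of both $A_{m,d}$ and $A'$. Enlarge both groups to $B_{km}$. Then the parts of the two covers lying over $U$ are both equal to $B_{km}\times_{\langle g\rangle}V^\circ$, with the same map to $T^{km}$.

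Now set
$$
\widehat A=A_{m,d}\times(-\tfrac12,-\tfrac14)\ \cup\ U\times I\ \cup\ A'\times(\tfrac14,\tfrac12),
$$
and glue the covers in the same way. The last coordinate is a continuous function on $\widehat A$. The part where it is $<\frac14$ is open in $A_{m,d}\times I$, and the part where it is $>-\frac14$ is open in $A'\times I$. Hence $\widehat A$ is Hausdorff, and so is its cover. Thus $\widehat A$ is a cubical manifold.

For small $\epsilon>0$, the path $z=e^{it}(\epsilon,\dots,\epsilon)$, $z'=-z$, $0\le t\le\pi$, with the other points at the centers of their balls, is a loop in $U$. Shrinking $z_b$ to $0$ for $b\ge2$ shows that it represents a transposition in $\Si_m<\pi_1(A_{m,d})$. In $\widehat A$ this loop can be moved into $A'$, where it contracts. The conjugates of a transposition generate $\Si_m$.
\end{proof}

\begin{proposition}\label{prop:stable}
If $A$ is a connected cubical manifold and $\alpha\in\{K,A\}$, then $\alpha^*[TA]$ is cubical.
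\end{proposition}
\begin{proof}
The group $\pi_1(A_\infty)$ is the restricted wreath product $\pi_1(A)\wr\Si_\infty$. The kernel of $j_*$ is perfect and $\pi_1(Q_0(A_+))$ is abelian, so this kernel is the commutator subgroup. It is normally generated by the alternating group $\Alt_5$. Indeed, the normal closure of $\Alt_5$ contains $\Alt_\infty$. Modulo this normal closure all copies of $\pi_1(A)$ are identified, and they commute with each other and with a transposition, so the quotient is abelian.

Let $C$ be a finite complex with fundamental group $\Alt_5$, mapped to $B\Si_5\subset A_\infty$ by the inclusion of groups. Using a mapping cylinder, we regard $C$ as a subcomplex of $A_\infty$. Let $C^+\supset C$ be its plus construction, a finite simply connected complex. An acyclic map is determined by its kernel on $\pi_1$, hence
$$
Q_0(A_+)\simeq A_\infty\cup_C C^+ .
$$
Therefore the map $K\to Q_0(A_+)$ defined by $\alpha$ factors, up to homotopy, through $F^+=F\cup_CC^+$, where $F\supset C$ is a finite connected subcomplex of $A_\infty$.

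By compactness, for large $m$ and then for large $d$, the inclusion $F\to A_\infty$ is homotopic to a map $f:F\to A_{m,d}$ which sends $\pi_1(C)$ into a conjugate of $\Si_m$. Take $N+d$ even. By Lemma \ref{lem:handle} the composite $F\to A_{m,d}\to\widehat A$ kills $\pi_1(C)$, so it extends to $f^+:F^+\to\widehat A$.

Let $\tau=TA\oplus\R^d$. By \eqref{eq:tangent} and Theorem \ref{thm:BPQ}, the classes $(f^+)^*[T\widehat A]$ and $\theta_\tau|_{F^+}$ agree on $F$. The inclusion $F\subset F^+$ is a homology equivalence of finite complexes, so it induces an isomorphism on $\KO$. Thus the two classes agree on $F^+$. Pulling back to $K$ we find that $\alpha^*[\tau]=\alpha^*[TA]$ is cubical.
\end{proof}

\medskip
{\em Proof of Theorem \ref{thm:bundles}.} For $n,e\ge2$ set
$$
A(n)=\bigl(\Sym^nE\times(I^e\setminus\{0\})\bigr)/(\Z/2),\qquad D(n)=(\C\P^{n-1}\times S^{e-1})/(\Z/2).
$$
In both cases $\Z/2$ acts by complex conjugation on the first factor and by $-1$ on the second. Conjugation acts on $E=T^2$ by a signed permutation, so $A(n)$ is a connected cubical manifold. The manifolds $D(n)$ exhaust $BO(2)$ as $n,e\to\infty$, and $\eta$ is induced by the hyperplane bundle $\CO(1)$ with its conjugation.

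The sum map $\Sym^nE\to E$ is a submersion which commutes with conjugation. Its fiber over $0$ is the linear system $|n\cdot 0|\cong\C\P^{n-1}$ with the standard conjugation. This gives an embedding $D(n)\subset A(n)$. By the Euler sequence,
$$
T(\Sym^nE)|_{\C\P^{n-1}}\cong T\C\P^{n-1}\oplus\C\cong\CO(1)^{\oplus n}
$$
as real bundles with involution. Hence
$$
[TA(n)]|_{D(n)}=n[\eta]+e[\ell],
$$
where $\ell$ is the real line bundle associated with the double cover of $D(n)$.

Given $\xi\in\KO(K)$, take $\beta$ as in Theorem \ref{thm:becker}. Since $K$ is finite, $\beta$ comes from $\{K,D(n)\}$ for some $n$ and $e$. Let $A=A(n)\times A(n+1)$. Let $i_0,i_1:D(n)\to A$ be the maps into the two factors, the second one through $D(n)\subset D(n+1)$. Then $i_1^*[TA]-i_0^*[TA]=[\eta]$. Thus the stable map $\alpha=i_1\beta-i_0\beta$ satisfies $\alpha^*[TA]=\xi$, and Proposition \ref{prop:stable} applies. \qed

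\section{Proof of Theorem \ref{thm:top}}

By Theorem \ref{thm:bundles} there are a cubical manifold $A$ and a map $f:M\to A$ with $f^*[TA]=[TM]$. Suppose first that $M$ is closed. For large $a$ there is a smooth embedding $M\to A\times I^a$ whose first component is homotopic to $f$. Its normal bundle is stably trivial and has rank $c>\dim M$, so it is trivial. Thus the cubical manifold $A\times I^a$ contains an open subset diffeomorphic to $M\times\R^c$. Lemma \ref{lem:PL} transfers this subset to the underlying polyhedron of the orbifold, which has no mirrors.

If $\partial M\ne\emptyset$, we use instead a neat embedding $M\to A\times I^a\times[0,\frac12)$. Its normal bundle is again trivial. The interval $[0,\frac12)$ is the underlying space of the cubical orbifold $(I,\{\pm1\})$, so we conclude in the same way. \qed

\section{Complexes of toric varieties}\label{sec:toric}

From now on $P$ and $\CO=(\t A,G,\delta)$ are as in Theorem \ref{thm:alg}. We identify $P\times\R^c$ with an open subset of $|\CO|$. Thus $\t A$ has dimension $N=n+c$. Set $R=P\times[-1,1]^c$.

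\medskip
{\bf Triangulations.} Divide $T^N$ into cubes of side $1/k$, with $k$ large, and let $\CT_0$ be the barycentric subdivision. An affine function of the flat coordinates is {\em integral} if it takes integer values on $\frac1{2k}\Z^N$. The germs of integral affine functions along a simplex $\si$ form a lattice $\Lambda_\si\cong\Z^{N+1}$. Evaluation at a rational point $v\in\si$ spans a ray in the dual space, with primitive generator $e_v$. For every simplex of $\CT_0$, the vectors $e_v$ of its vertices are part of a basis. This property is preserved by the derived subdivision in which the new vertex of each $\si$ corresponds to $\sum_{v\in\si}e_v$. Let $\CT_r$ be the result of $r$ such subdivisions. It is $B_N$-invariant.

The preimage of $R$ in $\t A$ is compact. So, for large $k$, lifts of simplices of $\CT_0$ form a finite $G$-invariant complex $K_0\subset\t A$ whose interior contains this preimage, and each closed star in $K_0$ maps isometrically into a small ball of $T^N$. Let $K_r$ be the subdivision of $K_0$ induced by $\CT_r$. For $r\ge2$ no two vertices of a simplex of $K_r$ lie in one orbit, and $K_r/G$ is a simplicial complex whose simplices are the orbits of simplices \cite[III.1]{Bredon}.

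Suppose that some of the vertices are given colors $0,\dots,c$. We call a simplex $\si$ {\em rainbow} if it has vertices of all colors, and let $\si_j$ be its face spanned by the vertices of color $j$. The products $\si_0\times\dots\times\si_c$, with $\si$ rainbow, form a cell complex $\Pi$.

\begin{lemma}\label{lem:color}
For some $r\ge2$ there is a $G$-invariant coloring of some vertices of $K_r$ such that:

1. All vertices of a rainbow simplex are colored, and the open star of such a simplex in $K_r$ is open in $\t A$.

2. $\Pi/G$ is PL homeomorphic to $P$.
\end{lemma}
\begin{proof}
Let $t_1,\dots,t_c$ be the coordinates on $\R^c$. Triangulate $R$ so that on every simplex each $t_i$ is linear and does not change sign. By \cite[Chapter 1, Lemma 4]{Zeeman}, some iterated derived subdivision $K'$ of $K_2/G$, with suitably placed new vertices, contains a subdivision of this triangulation as a subcomplex. After one more derived subdivision the subcomplex is full. For some $r$ there is a simplicial isomorphism $K'\cong K_r/G$ which preserves each simplex of $K_2/G$. So it is enough to color $K'$.

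Give a vertex $v\in R$ the color $\max\{i:t_i(v)>0\}$, or the color $0$ if there is no such $i$. Leave the other vertices uncolored. The colored vertices of a rainbow simplex span a face contained in $R$, and all $t_i$ are nonnegative on this face. Hence its vertices of color $0$ lie in $P\times\{0\}$. Since $P\times(-1,1)^c$ is open, every simplex containing such a vertex lies in $R$. Such a vertex also lies in the image of the interior of $K_0$, a property which depends only on its carrier in $K_2/G$. This proves part 1.

Choose $C>0$ such that $t_i(v)\ge1/C$ for all vertices $v$ of color $i\ge 1$. Choose $p=(p_1,\dots,p_c)$ with positive entries such that
$$
C(p_{i+1}+\dots+p_c)<p_i\quad\text{for } 0\le i<c,\qquad\text{where } p_0=1 ,
$$
and all $p_i<1$ for $i\ge1$. If a simplex $\si\subset R$ meets $P\times\{p\}$, then all $t_i\ge0$ on $\si$, so $t_i=0$ on $\si_j$ for $j<i$. Write a point of $\si$ as a convex combination $\sum r_jy_j$ with $y_j\in\si_j$. It lies in $P\times\{p\}$ if and only if
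$$
r_i\,t_i(y_i)+\sum_{j>i}r_j\,t_i(y_j)=p_i,\qquad i=1,\dots,c .
$$
Every solution has $r_i\le Cp_i$ for $i\ge1$. By the choice of $p$ it therefore has $r_i>0$ for all $i\ge0$, so $\si$ is rainbow. Conversely, if $\si$ is rainbow, then for any $(y_0,\dots,y_c)$ this triangular system has a unique solution, and all $r_i$ are positive. Thus the convex polytope $\si\cap(P\times\{p\})$ is homeomorphic to $\si_0\times\dots\times\si_c$, compatibly with faces. The cell complexes $P\times\{p\}$ and $\Pi/G$ then have isomorphic face posets, hence are PL homeomorphic.
\end{proof}

Since $P$ is connected, $G$ is transitive on the components of $\Pi$. We keep one component, together with its rainbow simplices, and replace $G$ by its stabilizer. Thus $\Pi$ is connected.

\medskip
{\bf The variety $Z$.} For a rainbow simplex $\si$ consider the smooth affine toric variety
$$
U_\si=\Spec\C[\,\mu\in\Lambda_\si:\ \mu\ge0\text{ on }\si\,].
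$$
It is the product of a torus and an affine space with coordinates $x_v$, indexed by the vertices of $\si$. Set
$$
h_j=\prod_{v\in\si_j}x_v,\qquad Z_\si=\{h_0=\dots=h_c=0\}\subset U_\si .
$$
A face $\rho\subset\si$ defines an open subset of $U_\si$. Its intersection with $Z_\si$ is $Z_\rho$ if $\rho$ is rainbow, and is empty otherwise. We glue $Z_\si$ to $Z_{\si'}$ along $Z_{\si\cap\si'}$. The result is a reduced local complete intersection $Z$ of dimension $n$, on which $G$ acts. It is separated, because two intersecting simplices lift to simplices of one triangulation of $\R^N$, and so belong to one fan.

The {\em strata} of $Z$ are the closed torus orbits $O_\si\subset U_\si$. The closure $V_\si$ of $O_\si$ is the smooth toric variety defined by the star of $\si$. It is complete by Lemma \ref{lem:color}. The components of $Z$ are the $V_\si$ for which $\si$ has one vertex of each color. Each toric boundary divisor of a component lies in exactly two components.

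\begin{lemma}\label{lem:Z}
1. $Z$ is connected and projective.

2. $\omega_Z$ has a nowhere vanishing section on which $g\in G$ acts by $\det g=\pm1$.

3. A general point of each stratum has trivial stabilizer. If $\CO$ has no mirrors, the fixed set of every $g\ne1$ has codimension $\ge2$ in $Z$.
\end{lemma}
\begin{proof}
1. $Z$ is proper, and it is connected because $\Pi$ is. For projectivity we use Mumford's polarization \cite{Mumford}. There is a convex function $\phi$ on $\R^N$ whose domains of linearity are the top-dimensional simplices of the lift of $\CT_r$, which is integral on each of them, and such that $\phi(y+b)-\phi(y)$ is affine for every $b\in\Z^N$. To get it, start with the function which is linear on the cubes and agrees with $\sum y_i^2$ at their vertices. Add a small periodic rational perturbation for each successive subdivision, and clear denominators. The function $\phi$ is locally defined on $\t A$ up to integral affine functions. Its representatives which vanish on $\si$ differ by elements of $\Lambda_\si$ which are units on $U_\si$. So $\phi$ defines a line bundle on $Z$. By convexity this bundle is ample on every $V_\si$, hence on $Z$.

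2. The functions $2ky_1,\dots,2ky_N,1$ form a basis of $\Lambda_\si$, where $y_i$ are the flat coordinates. The wedge product of the logarithmic differentials of the corresponding characters does not change when the $y_i$ are shifted by integers, and $g$ multiplies it by $\det g$. Since all vertices of $\si$ are colored, it generates $\omega_{U_\si}(\sum_j\operatorname{div}h_j)$. The colors are ordered and $G$-invariant, so its iterated residues glue to the required section.

3. If $g\ne1$ fixes a point of $O_\si$, it preserves $\si$ and so fixes every vertex of $\si$. It then acts trivially on the span of the $e_v$. Since $g$ has finite order, it acts on the torus $O_\si$ by a group automorphism whose fixed set has codimension $\operatorname{rank}(g-1)$. This rank is positive, and it is at least $2$ unless $g$ is a reflection.
\end{proof}

\section{Deformations of cones}

The following lemma is a variant of the construction of flat manifolds with prescribed holonomy \cite{AK}.

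\begin{lemma}\label{lem:abelian}
There is an abelian variety $S$ with a free action of $G$, such that $G$ acts on $H^0(S,\omega_S)$ by the character $\det$.
\end{lemma}
\begin{proof}
Let each cyclic subgroup $\Gamma<G$ act faithfully on $E$ by translations. Let $S_\Gamma\cong E^{[G:\Gamma]}$ be the variety of $\Gamma$-equivariant maps $s:G\to E$, with the action $(gs)(\gamma)=s(\gamma g)$. Evaluation at $1$ shows that $\Gamma$ acts freely on $S_\Gamma$. So $G$ acts freely on $\prod_\Gamma S_\Gamma$. It acts by translations and permutations of the factors, and hence multiplies the volume form by signs. We correct this character by one more factor $E$, on which $G$ acts through $\pm1$.
\end{proof}

We will treat two cases together.

\smallskip
{\bf Case 1.} $W=Z\times S$, where $S$ is as in Lemma \ref{lem:abelian}. Then $G$ acts freely on $W$, and $\omega_W$ has an invariant generator $\Omega$.

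{\bf Case 2.} $\CO$ has no mirrors, $S$ is a point and $W=Z$. Then $\omega_W$ has a generator $\Omega$ which is invariant up to sign.
\smallskip

The strata of $W$ are the products $O_\si\times S$. Embed $W$ equivariantly in a projective space $\P$ of large dimension. Embeddings of an analytic germ in smooth germs are unique up to adding linear equations. So we can cover $W$ by finitely many analytic charts of $\P$ in which its ideal is generated by squarefree monomials $h_0,\dots,h_{q-1}$ in disjoint sets of variables. Here $q$ is the codimension of $W$, the monomials $h_0,\dots,h_c$ are those of \S\ref{sec:toric}, and the others are single coordinates.

The next proposition replaces the embedding theorem of \cite{K1}, which gives isolated singularities only in low dimensions.

\begin{proposition}\label{prop:Y}
There is a normal $G$-variety $Y$ which contains $W$ as a Cartier divisor, and an equivariant projective morphism $Y\to\t X$ onto a normal affine variety which contracts $W$ to a point and is an isomorphism elsewhere, such that:

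1. At a general point of each stratum, $W\subset Y$ is analytically isomorphic to
$$
\{\la=0\}\subset\{h_0=\dots=h_c=\la\}\subset U_\si\times S\times\C .
$$

2. In Case 1, $Y\setminus W$ is smooth.

3. $\Omega$ extends to a generator of $\omega_Y(W)$ on which $G$ acts by the same character.
\end{proposition}
\begin{proof}
Let $\CN$ be the normal bundle of $W$ in $\P$. Take $L=\CO_\P(l)$ with $l$ large and divisible by $|G|$, so that $L$ descends to an ample line bundle on $\P/G$. By Serre's theorems we may assume that
\begin{equation}\label{eq:van}
H^1(W,L^i)=H^1(W,\CN\otimes L^i)=0\quad\text{for all } i\ge1,
\end{equation}
and that the invariant sections of $\CN\otimes L$ generate it at all points with trivial stabilizer.

\medskip
{\bf Step 1: The first order term.} In a chart, an invariant section $\nu$ of $\CN\otimes L$ is a tuple of functions $u_j=\nu(h_j)$ on $W$. By Sard's theorem we can choose $\nu$ with the following property. In every chart, on the part of every stratum where stabilizers are trivial, the map $(u_0,\dots,u_{q-1})$ is transversal to all coordinate subspaces of $\C^q$. In particular, by Lemma \ref{lem:Z}, no $u_j$ vanishes at a general point of a stratum.

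\medskip
{\bf Step 2: A formal deformation.} Let $\BL$ be the total space of $L^{-1}$, with fiber coordinate $\la$, and let $\P_i\subset\BL$ be the $i$-th infinitesimal neighborhood of the zero section $\P$. The equations $h_j=\la u_j$ define a $G$-invariant subscheme $W_1\subset\P_1$. Suppose that we have an invariant subscheme $W_{i-1}\subset\P_{i-1}$ extending $W_1$ and locally given by $q$ equations. Its local extensions to $\P_i$, obtained by lifting the equations, form a torsor under $\CN\otimes L^i$. By \eqref{eq:van} there is a global extension. The global extensions form an affine space, on which the finite group $G$ has a fixed point. By induction we get an invariant formal subscheme of $\BL$ along $\P$.

\medskip
{\bf Step 3: Algebraization.} Let $\CB=\Spec\bigoplus_{i\ge0}H^0(\P,L^i)^G$, with vertex $o$. The morphism $\BL\to\CB$ is projective. It is finite over $\CB\setminus\{o\}$, and its reduced fiber over $o$ is $\P$. Consider the functor which assigns to a $\CB$-algebra $\mathcal R$ the set of $G$-invariant closed subschemes of $\BL\times_\CB\Spec\mathcal R$ that are locally defined by $q$ equations. It is locally of finite presentation. By Grothendieck's existence theorem, Step 2 gives an element of it over the completed local ring of $o$. By Artin approximation \cite[Theorem 1.12]{Artin}, there is an element $Y$ over an affine \'etale neighborhood $\CB'$ of $o$ which agrees with the formal one modulo $\mathfrak m_o^2$. We may assume that $\CB'$ has only one point over $o$. Since $\mathfrak m_o\CO_\BL\subset(\la)$, we have $Y\cap\P_1=W_1$.

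Therefore, near a point of $W$, the ideal of $Y$ contains elements
\begin{equation}\label{eq:Y}
h_j-\la u_j,\qquad j=0,\dots,q-1,
\end{equation}
where now $u_j$ are functions on $\BL$ extending those of Step 1. These elements generate the ideal. Indeed, it has $q$ generators, and the elements \eqref{eq:Y} restrict to a minimal system of generators of the ideal of $W$ in $\P$. Together with $\la$ they form a regular sequence. So $Y$ is a local complete intersection near $W$, and $W$ is a Cartier divisor with conormal bundle $L$. As $Y\to\CB'$ is proper, shrinking $\CB'$ replaces $Y$ by an arbitrarily small Zariski neighborhood of $W$. We will do this without further mention.

\medskip
{\bf Step 4: Local structure.} If $u_j\ne0$ at a point of $W$, we absorb $u_j$ into one of the variables of $h_j$ which vanish there, and the $j$-th equation becomes $h_j=\la$. This proves part 1. In particular $Y$ is smooth at general points of the strata of codimension $\le1$ in $W$. A singular divisor of $Y$ meeting the Cartier divisor $W$ would contain such a stratum, since $Y$ is smooth at all smooth points of $W$. Hence $Y$ is normal.

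In Case 1 take any point of $W$, and let $J$ be the set of $j$ such that $u_j$ vanishes there. By Step 1, the function $\la$, the variables of the $h_j$ which vanish at this point, and the $u_j$ with $j\in J$ are part of a coordinate system on $\BL$. Where $\la\ne0$, the equation $h_j=\la u_j$ with $j\in J$ can be solved for $u_j$. The equation $h_j=\la$ with $j\notin J$ can be solved for one variable of $h_j$. Each of these unknowns occurs in only one equation. This proves part 2.

Since $W$ is connected, $Y$ is irreducible. We take $\t X=\Spec H^0(Y,\CO_Y)$. The morphism $Y\to\t X$ has connected fibers and is finite outside $W$, so it is the required contraction.

Finally, $\omega_Y(W)|_W=\omega_W$. By \eqref{eq:van}, $\Omega$ extends to all infinitesimal neighborhoods of $W$. By the theorem on formal functions it extends to $Y$. Averaging over $G$ gives an extension with the same character, and it generates $\omega_Y(W)$ near $W$.
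\end{proof}

\section{Constructing log canonical singularities}

{\em Proof of Theorem \ref{thm:alg}.} Let $Y\to\t X$ be as in Proposition \ref{prop:Y}. Set
$$
X=\t X/G,\qquad \overline Y=Y/G,\qquad \overline W=W/G,
$$
and let $x\in X$ be the image of $W$. In Case 1 the group $G$ acts freely on $Y$, so $X\setminus\{x\}$ is smooth. In Case 2 we have $\dim X=n+1$. In this case no $g\ne1$ fixes a divisor of $Y$ pointwise: such a divisor would meet $W$ in codimension $\le1$, contrary to Lemma \ref{lem:Z}. So in both cases $Y\to\overline Y$ is \'etale in codimension $1$.

The generator of $\omega_Y(W)$ descends to $\overline Y$ in Case 1, and its square descends in Case 2. Hence $K_X$, respectively $2K_X$, is Cartier, and $K_{\overline Y}+\overline W$ is the pull-back of $K_X$.

Let $Y^\circ\subset Y$ be the largest open subset on which $G$ acts freely and the pair $(Y,W)$ is toroidal, i.e., locally analytically isomorphic to a toric variety with its boundary. The equations $h_0=\dots=h_c=\la$ define the affine toric variety of the cone over $\si_0\times\dots\times\si_c$, times a smooth factor, and $\la=0$ is its boundary. So $Y^\circ$ meets every stratum of $W$, by Lemma \ref{lem:Z} and Proposition \ref{prop:Y}.

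\begin{lemma}\label{lem:lc}
The pair $(Y,W)$ is lc, and each of its lc centers meets $Y^\circ$.
\end{lemma}
\begin{proof}
The closed set $Y\setminus Y^\circ$ contains no stratum. So near any point of $W$ there is an effective Cartier divisor $H$ which contains $Y\setminus Y^\circ$ and contains no stratum. The normalization of $W$ is a disjoint union of smooth varieties $V_\si\times S$. At a general point of each stratum of codimension $1$, the variety $Y$ is smooth and $W$ has a normal crossing. Hence the different of $W+\epsilon H$ on $V_\si\times S$ is $\partial V_\si\times S+\epsilon H$, where $\partial V_\si$ is the toric boundary. This boundary has simple normal crossings and $H$ contains none of its strata, so the different is lc for small $\epsilon>0$. By inversion of adjunction, $(Y,W+\epsilon H)$ is lc near the chosen point. Therefore $(Y,W)$ is lc there, and no lc center through this point lies in $H$. There are only finitely many lc centers, so after shrinking $Y$ all of them meet $W$.
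\end{proof}

Since $Y\to\overline Y$ is finite and \'etale in codimension $1$, the pair $(\overline Y,\overline W)$ is lc and its lc centers are the images of those of $(Y,W)$; see \cite[Proposition 5.20]{KM} and its proof. They all meet $\overline Y^\circ=Y^\circ/G$. The lc centers of a toroidal pair lie in its boundary. Thus $X$ is lc, and it is klt away from $x$.

It remains to compute $\CD(X)$. The components of $W$ are smooth, and the strata $O_\si\times S$ are irreducible. So $(Y^\circ,W\cap Y^\circ)$ is a toroidal embedding without self-intersections, and its conical complex is the cone over $\Pi$. The group $G$ acts freely on $Y^\circ$. Two distinct components of $W$ in one orbit are disjoint, because no two vertices of a simplex lie in one orbit. Hence $(\overline Y^\circ,\overline W\cap\overline Y^\circ)$ is also a toroidal embedding without self-intersections, and its conical complex is the cone over $\Pi/G$.

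By \cite[Chapter II]{KKMS}, this embedding has a projective toroidal resolution, given by a subdivision of the conical complex. The log pull-back of $\overline W$ to it is a reduced simple normal crossing divisor whose dual complex is a subdivision of $\Pi/G$. Extend this resolution to a projective modification of $\overline Y$, and resolve the result without changing its simple normal crossing locus \cite{Szabo}. We get a log resolution $f:X'\to X$. Write $K_{X'}+\Delta=f^*K_X$. Every stratum of $\Delta^{=1}$ maps onto an lc center of $(\overline Y,\overline W)$, so it meets the preimage of $\overline Y^\circ$. Hence the dual complex of $\Delta^{=1}$ can be computed over $\overline Y^\circ$. We conclude that
$$
\CD(X)\cong\Pi/G\cong P
$$
as polyhedra, by Lemma \ref{lem:color}. \qed

\medskip
{\em Proof of Theorem \ref{thm:main}.} Take the orbifold provided by Theorem \ref{thm:top} and apply Theorem \ref{thm:alg} with $P=M$. If $M$ is closed the orbifold has no mirrors, so both parts follow. \qed

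\end{document}
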